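\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\Max}{Max}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rs}{\mathcal{R}}

\begin{document}

\begin{center}
{\huge Tight Bounds for Parity at Depth Four and Beyond}\\[8mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent\small
{\bf Abstract.}~
We show that the smallest depth-$4$ circuit for the $n$-bit parity function has $\Theta(n^{1/3}2^{n^{1/3}})$ gates. More generally, we determine the depth-$d$ complexity of parity up to an absolute constant factor for all $d\le 1+\log n/(2\log\log n)$. Bounds of this precision were previously known only for $d\le 3$. The proof applies the satisfiability coding lemma to subcubes, with a random order of the variables that adapts to the circuit.
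\end{quote}

\section{Introduction}

The textbook way to compute parity in small depth is to split the input into blocks, compute the parity of each block by brute force, and recurse. Can a cleverer circuit do better? The known lower bounds answer this question with varying precision.
\begin{enumerate}
\item At every depth $d$, random restrictions~\cite{FSS84,Ajt83,Yao85,Has86} give the bound $2^{\Omega(n^{1/(d-1)})}$. This is tight up to a constant factor \emph{in the exponent}.
\item Top-down arguments, which began at depth~3~\cite{HJP95}, now reach the same precision at every fixed depth. G\"o\"os, Riazanov, Sofronova, and Sokolov~\cite{GRSS23} proved the bound $2^{n^{1/3-o(1)}}$ at depth~4, and Korten~\cite{Kor26} proved $2^{\epsilon_d n^{1/(d-1)}}$ at depth $d$, for some $\epsilon_d>0$.
\item At depth~3, Paturi, Pudl\'ak, and Zane~\cite{PPZ99} determined \emph{the size itself} up to a constant factor. It is $\Theta(n^{1/4}2^{\sqrt n})$.
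\end{enumerate}

To our knowledge, no result of the third kind was known at any depth $d\ge4$. We prove one. Throughout, a circuit consists of $\land$ and $\lor$ gates of unbounded fanin applied to input literals. It need not be layered, and its size is the number of $\land$ and $\lor$ gates. (Allowing internal negations changes the size by a factor of at most~2.) We write $\log$ for $\log_2$.

\begin{theorem}\label{thm:four}
The smallest depth-$4$ circuit computing the $n$-bit parity has $\Theta\big(n^{1/3}\,2^{n^{1/3}}\big)$ gates.
\end{theorem}

This is the case $d=4$ of our main result, which says that the textbook circuit, with suitable block sizes, is optimal up to a constant that does not even depend on the depth.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large, let $d\ge 3$, and suppose that $m\coloneqq n^{1/(d-1)}$ is at least $\log^2 n$. Then the smallest circuit of depth at most $d$ computing the $n$-bit parity has
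\[
\Theta\Big(d\cdot\sqrt{n/m}\cdot 2^{m}\Big)
\]
gates. The implied constants are absolute.
\end{theorem}

The hypothesis is equivalent to $d\le 1+\log n/(2\log\log n)$. The formula becomes false just beyond this range (Remark~\ref{rem:range}), and we leave open the exact order of growth at larger depths.

Our main tool is the satisfiability coding lemma of~\cite{PPZ99}. From~\cite{GRSS23,Kor26} we take the idea of studying a gate by freeing random coordinates around one of its inputs. Unlike those two works, our proof is not a top-down adversary argument: it assigns weights to the coordinates by induction from the bottom of the circuit.

Sharp constants in the exponent for parity have also been obtained for depth-3 formulas~\cite{Hir17} and for subspace-invariant formulas~\cite{Ros17}. In a different direction, some explicit functions other than parity are now known to require size $2^{\Omega_d((n\log n)^{1/(d-1)})}$; see Li and Zhong~\cite{LZ26}, who build on work of OpenAI~\cite{Ope26} and Chukhin.

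\section{Proof overview}\label{sec:overview}

We first recall the depth-3 argument of~\cite{PPZ99}, in a language that suits every depth. We then describe three obstacles to extending it. The discussion in this section is informal, but the definitions and the three lemmas are precise. The lemmas are proved in Section~\ref{sec:tools}.

\subsection{Depth 3 via coding}

\paragraph{Gates as sets.}
By merging adjacent gates of the same type, we may assume that $\land$ and $\lor$ alternate along every path. Identify an $\land$-gate with the set of inputs it accepts, and an $\lor$-gate with the set of inputs it rejects. Identify a literal with the set of inputs it rejects when it feeds an $\land$-gate, and with the set it accepts when it feeds an $\lor$-gate. Then \emph{every gate is the complement of the union of its children}.

We regard all $2n$ half-cubes as gates of \emph{height} $0$. The height of any other gate is one more than the largest height of a child. For $j\ge1$, let $S_j$ be the number of gates of height exactly $j$. In a depth-$d$ circuit for parity, the children of the output gate have height at most $D\coloneqq d-1$, and their union is one of the two parity classes.

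\paragraph{Subcubes and exits.}
For a subcube $\sigma\subseteq\{0,1\}^n$, let $\free(\sigma)$ be its set of free coordinates. Points count as subcubes. For $P\subseteq[n]$, let $\sigma+P$ be the subcube obtained by also freeing the coordinates in $P$, and write $\sigma+v$ for $\sigma+\{v\}$. An \emph{$\epsilon$-restriction} of a subcube $R$ is the random subcube $x+P$, where $x\in R$ is uniform and $P$ contains each element of $\free(R)$ independently with probability $\epsilon$. We write $\Rs_p$ for the distribution of a $p$-restriction of $\{0,1\}^n$.

If $\sigma$ is contained in a gate $g$, its set of \emph{exits} is
\[
\partial_g\sigma~\coloneqq~\{v\in[n]:\sigma+v\not\subseteq g\}.
\]
Exits are fixed coordinates of $\sigma$, and they persist: if $\sigma\subseteq\sigma'\subseteq g$, then $\partial_g\sigma\subseteq\partial_g\sigma'$. If $g$ has positive height, then every exit $v$ has a \emph{witness} $(h,z)$, namely a child $h$ of $g$ and a point $z\in h\cap(\sigma+v)$. Flipping bit $v$ of $z$ gives a point of $\sigma$, which lies outside $h$. Hence $v\in\partial_h z$.

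\medskip
The next lemma is the coding lemma of~\cite{PPZ99}, with subcubes in place of points.

\begin{lemma}[Coding]\label{lem:coding}
Let $g$ be a gate of positive height, $R$ a subcube, $P\subseteq\free(R)$, and $v_1,\dots,v_k$ a list of distinct elements of $\free(R)$. For a subcube $\sigma\subseteq g$, call $v_i$ \emph{forced} if it is an exit of $\sigma$ and has a witness $(h,z)$ with $z+\{v_1,\dots,v_{i-1}\}\subseteq h$. Let $F(\sigma)$ be the number of forced coordinates. Then
\[
\E_{x\sim R}\big[\one[x+P\subseteq g]\cdot 2^{F(x+P)}\big]~\le~1.
\]
\end{lemma}

Consider a depth-3 circuit for parity, so that $m=\sqrt n$. A gate of height~1 is a subcube. If its codimension is $a$, then $a2^{n-a}$ edges of the cube leave it. Thus a typical edge leaves only gates of codimension at most about $\beta_1\approx\log(S_1m/n)$. Now let $x$ be a point in a child of the output gate. All $n$ coordinates are exits of $x$. In a uniformly random list, an exit whose witness has codimension $a$ is forced with probability at least $1/a$. So about $n/\beta_1$ coordinates are forced, and Lemma~\ref{lem:coding} gives $\beta_2\approx\log S_2\gtrsim n/\beta_1$.

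At depth $D+1$ we aim for the analogous inequality
\begin{equation}\label{eq:goal}
\beta_1\beta_2\cdots\beta_D~\ge~n\cdot e^{-O(D/m)},\qquad\text{where }\beta_j\approx\log(S_jm^j/n).
\end{equation}
In the textbook circuit, $\beta_j$ is essentially the block size at height $j$. The lower bound follows from~\eqref{eq:goal} by the AM--GM inequality. We can afford to lose only a factor $1+O(1/m)$ at each height.

\subsection{Higher depths via weighted coding}

\paragraph{Challenge 1: What replaces codimension?}
A witness $(h,z)$ is no longer a subcube in general. We measure it by how long a randomly growing subcube around $z$ stays inside $h$.

Give each coordinate $v$ an independent Poisson clock of rate $\gamma_v\ge0$, and \emph{accept} each of its rings independently with probability $w_v\in(0,1]$. Let $Q_t$ be the set of coordinates that have had an accepted ring by time $t$. The \emph{survival time} of a point $z\in h$ is
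\[
T_{h,z}~\coloneqq~\inf\{t: z+Q_t\not\subseteq h\}.
\]
Given a starting subcube $\sigma_0$ with $z\in\sigma_0\subseteq h$, we also define the \emph{greedy subcube} $\sigma_t\subseteq h$. Whenever a clock rings, accepted or not, we free its coordinate unless it is an exit of the current subcube.

\begin{lemma}[Survival]\label{lem:survival}
In this setting the following hold.
\begin{enumerate}
\item[(a)] If $u\in\partial_hz$ and $\gamma_u>0$, then with probability $\gamma_uw_u\E[T_{h,z}]$ the time $T_{h,z}$ is the time of the first accepted ring of $u$.
\item[(b)] For every $t\ge0$, we have $\Pr[T_{h,z}>t]\ge\E\exp\big(-\int_0^t\sum_{v\in\partial_h\sigma_r}\gamma_vw_v\,dr\big)$.
\end{enumerate}
\end{lemma}

Suppose we list the coordinates in the order of their first accepted rings. If $(h,z)$ is a witness for an exit $u$, then the event in~(a) implies that $u$ is forced. This suggests an induction. If subcubes of height-$j$ gates have few exits, then survival times are long. Exits of height-$(j+1)$ gates are then often forced, so by Lemma~\ref{lem:coding} there are typically few of them.

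\paragraph{Challenge 2: Witnesses are not random.}
Lemma~\ref{lem:coding} describes a subcube whose free coordinates are chosen independently of the values of the others. The greedy subcube around a witness is not of this kind. However, we can arrange that it is a \emph{maximal} subcube of $h\cap\rho$ for a truly random subcube $\rho$. Let $\Max(h,\rho)$ denote the set of maximal subcubes of $h\cap\rho$. The following lemma lets us take a union bound over this set.

\begin{lemma}[Counting]\label{lem:counting}
Let $\rho$ be an $\epsilon$-restriction of a subcube $R$, where $0<\epsilon\le1/2$. For every gate $h$, every nonnegative function $\Phi$ on the subcubes of $h$, and every $y\ge1$,
\[
\E\sum_{\sigma\in\Max(h,\rho)}y^{\dim\rho-\dim\sigma}\,\Phi(\sigma)
~\le~
\E\Big[\one[\rho\subseteq h]\cdot\Phi(\rho)\cdot(1+4\epsilon y)^{|\partial_h\rho\,\cap\,\free(R)|}\Big].
\]
\end{lemma}

Its proof compares the probabilities of two restrictions, as in Razborov's proof of the switching lemma~\cite{Raz95,Tha22}. Maximal subcubes (prime implicants) were previously studied in connection with the coding lemma by Talebanfard~\cite{Tal14}.

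\paragraph{Challenge 3: Shared gates.}
The induction above loses a polynomial factor in size. The term $\log(m^j/n)$ in $\beta_j$ comes from counting edges, so it is valid only in a \emph{typical} direction. A few directions may have witnesses with unusually short survival times. These witnesses may be shared by all the gates above them, in which case the few bad directions make up a large part of every set of exits.

We deal with this by slowing down the clocks of such directions. (Non-uniform orders also appear in Scheder's analysis of the PPSZ algorithm~\cite{Sch21}.) Which directions are bad depends on the input, whereas Lemma~\ref{lem:coding} needs a list that is independent of the point $x\in R$. We therefore let the acceptance probabilities depend only on a random ambient subcube, and we apply Lemma~\ref{lem:coding} inside it.

\section{Proof of Theorem~\ref{thm:main}}

Recall that $D=d-1\ge2$ and $n=m^D$. All implied constants are absolute, and $n$ exceeds a large absolute constant. Since $D\log n=\log^2n/\log m$, the hypothesis $m\ge\log^2n$ implies
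\begin{equation}\label{eq:range}
m~\ge~100D\log n.
\end{equation}

\subsubsection*{The upper bound}

For $j\in[D]$ let $e_j\coloneqq(j-\frac{D+1}2)\log m$ and $a_j\coloneqq\lceil m+e_j\rceil+1$. We have $\sum_je_j=0$ and $|e_j|\le\frac12\log n$. Using $\ln(1+t)\ge t-t^2$ for $|t|\le1/2$, we get
\[
\sum_j\ln\frac{a_j}m~\ge~\sum_j\Big(\frac{e_j+1}m-\frac{\log^2n}{m^2}\Big)~\ge~0.
\]
Hence $a_1\cdots a_D\ge n$. Take a tree of height $D$ whose nodes at height $j$ have $a_j$ children. Its leaves are the input bits, with surplus leaves set to~$0$. The \emph{value} of a node is the parity of the leaves below it.

For each node at height $j$ and each $\alpha\in\{0,1\}^{a_j}$, introduce a gate consisting of the inputs on which the children of the node have values $\alpha$. It is the complement of the union of those gates of the children (half-cubes, if $j=1$) that give some child the wrong value. One more gate computes the output. The number of gates of height $j\in[D]$ is
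\[
a_{j+1}\cdots a_D\cdot2^{a_j}~\le~2m^{D-j}\cdot 2^{m+2}m^{j-(D+1)/2}~=~8\sqrt{n/m}\cdot2^m,
\]
where we used $a_i\le m+\log n$ and~\eqref{eq:range}. This proves the upper bound.

\subsubsection*{The lower bound}

From now on we use only~\eqref{eq:range}, rather than $m\ge\log^2n$. Fix a circuit of depth at most $d$ and size $S$ that computes parity. We may assume that $S\le n2^m$. For $j\in[D]$ define
\[
\bar S_j\coloneqq\max\{S_j,2^m\},\qquad
\beta_j\coloneqq\log(\bar S_jm^j/n),\qquad
W_j\coloneqq\beta_1\cdots\beta_j,
\]
and let $W_0\coloneqq1$ and $K\coloneqq m+60\log n$. We have $|\beta_j-m|\le\log n$. By~\eqref{eq:range}, for all $0\le j\le D$,
\begin{equation}\label{eq:scales}
m^j/2~\le~W_j~\le~2m^j\qquad\text{and}\qquad m^j~\le~K^j~\le~2m^j.
\end{equation}

\subsubsection*{First step}

We begin with a crude bound on the number of exits, which will control our error terms. Call a subcube $\rho$ \emph{$j$-bad} if there are a gate $g$ of height at most $j$ and a subcube $\sigma\subseteq g\cap\rho$ with $|\partial_g\sigma|>K^j$. Any subcube containing a $j$-bad subcube is itself $j$-bad. We prove the following in Section~\ref{sec:crude}.

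\begin{lemma}[Crude bound]\label{lem:crude}
If $0\le j\le D$ and $p\le3\ln m/m^j$, then $\rho\sim\Rs_p$ is $j$-bad with probability at most~$n^{-5}$.
\end{lemma}

\subsubsection*{Second step}

A \emph{weight function} assigns a number $w(R,v)\in(0,1]$ to each subcube $R$ and coordinate $v$, in such a way that $w(R,v)=w(R+v,v)$. Given a weight function $w_j$, define the \emph{load} of a subcube $\sigma\subseteq g$ relative to $R$ by
\[
b_j(g,\sigma,R)~\coloneqq~\frac1{W_{j-1}}\sum_{v\in\partial_g\sigma}w_j(R,v).
\]
Let $p_j\coloneqq m^{1-j}$. The next lemma is the heart of the argument. We prove it in Section~\ref{sec:weights}.

\begin{lemma}[Weights]\label{lem:weights}
There are weight functions $w_1,\dots,w_D$ such that the following hold for every $j\in[D]$, where $C$ is an absolute constant.
\begin{enumerate}
\item[(W1)] For every gate $g$ of height $j$ and all $P\subseteq P'\subseteq[n]$,
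\[
\E_{x\sim\{0,1\}^n}\big[\one[x+P\subseteq g]\cdot2^{b_j(g,\,x+P,\,x+P')}\big]~\le~1.
\]
\item[(W2)] For $R\sim\Rs_{p_j}$ and an independent uniform $u\in[n]$, we have $\E\ln(1/w_j(R,u))\le Cj/m$.
\end{enumerate}
\end{lemma}

\subsubsection*{Final step}

The children of the output gate cover half of the cube. Each of them lies in a parity class, so each of their points has $n>K^{D-1}$ exits. A point that lies in a child of height less than $D$ is therefore $(D-1)$-bad. By Lemma~\ref{lem:crude} with $p=0$, the union $X$ of the children of height $D$ has density at least $1/3$.

Sample $R=x+P'\sim\Rs_{p_D}$ and a uniform $u\in[n]$. Let $b\coloneqq\sum_{v\in[n]}w_D(R,v)/W_{D-1}$. We sum (W1), with $P=\emptyset$, over the children of height $D$ and get $\E[\one[x\in X]\,2^b]\le S_D$. By Jensen's inequality,
\[
\E[b\mid x\in X]~\le~\log(3S_D)~\le~\beta_D+2.
\]
On the other hand, $\ln(1/w_D)$ is nonnegative, so conditioning on $x\in X$ at most triples its mean. By (W2) and Jensen's inequality,
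\[
\E[b\mid x\in X]~=~\frac n{W_{D-1}}\E[w_D(R,u)\mid x\in X]~\ge~\frac n{W_{D-1}}\,e^{-3CD/m}.
\]
Together these give~\eqref{eq:goal}: for an absolute constant $C'$,
\begin{equation}\label{eq:product}
\beta_1\cdots\beta_D~\ge~n\,e^{-C'D/m}.
\end{equation}
By the AM--GM inequality, the average of the $\beta_j$ is at least $me^{-C'/m}\ge m-C'$. The average of $\log(n/m^j)$ over $j\in[D]$ is $\log\sqrt{n/m}$. A second application of AM--GM gives
\[
S+D2^m~\ge~\sum_j\bar S_j~\ge~D\Big(\prod_j\bar S_j\Big)^{1/D}~\ge~2^{-C'}D\sqrt{n/m}\cdot2^m.
\]
Since $\sqrt{n/m}\ge n^{1/4}$, the term $D2^m$ is negligible. This proves Theorem~\ref{thm:main}.

\begin{remark}[The range of depths]\label{rem:range}
Suppose that $m=(\log^2n)/\lambda$, where $\lambda\to\infty$ and $\lambda\le(\log\log n)/100$. Then $D\to\infty$, and \eqref{eq:range} and~\eqref{eq:product} still hold. Assume that $S=O(d\sqrt{n/m}\,2^m)$. Then $\beta_j\le m-\frac15\log n$ for all $j\le D/4$. Apply $\ln(1+t)\le t-t^2/3$, valid for $|t|\le1/2$, to each factor $\beta_j/m$ in~\eqref{eq:product}. This shows that the average of the $\beta_j$ is at least $m+\Omega(\lambda)$. The last display then gains a factor $2^{\Omega(\lambda)}$, contradicting the assumption. So the formula in Theorem~\ref{thm:main} fails for such $m$.
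\end{remark}

\subsection{Proof of Lemma~\ref{lem:crude}}\label{sec:crude}

We show by induction on $j$ that the probability is at most $\delta_j\coloneqq jm^jn^{-7}$, which is at most $n^{-5}$. A subcube of a half-cube has exactly one exit, so no subcube is $0$-bad.

For the step from $j$ to $j+1$, we may take $p=3\ln m/m^{j+1}$ by monotonicity. Let $\rho\sim\Rs_p$. Give every coordinate a clock of rate~$1$, accept all rings, and let $t^*\coloneqq\ln m/K^j$. Call a subcube $\sigma$ \emph{safe} if
\[
\Pr[\,\sigma+Q_{t^*}\text{ is $j$-bad}\,]~\le~1/m.
\]
Subcubes of safe subcubes are safe. The subcube $\rho+Q_{t^*}$ has distribution $\Rs_{p'}$ with $p'\le p+t^*\le3\ln m/m^j$. By the induction hypothesis and Markov's inequality, $\rho$ is unsafe with probability at most $m\delta_j$.

\begin{claim}\label{clm:safe}
For every gate $g$ of height between $1$ and $j+1$,
\[
\E\big[\one[\rho\subseteq g\text{ and $\rho$ is safe}]\cdot2^{(1-2/m)|\partial_g\rho|/K^j}\big]~\le~2.
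\]
\end{claim}
\begin{proof}
List the coordinates in the order of their first rings, and fix a safe $\sigma\subseteq g$. Let $\pi_v(t)$ be the probability that $\sigma+v+Q_t$ is $j$-bad but $\sigma+Q_t$ is not. Then $\sum_v\pi_v(t)$ is the derivative of $\Pr[\sigma+Q_t\text{ is $j$-bad}]$. Hence $\sum_v\int_0^{t^*}\pi_v(t)\,dt\le1$.

Let $v\in\partial_g\sigma$ have witness $(h,z)$, and start the greedy subcube at $\sigma_0=\{z\}$. Up to time $t$ it stays inside $\sigma+v+Q_t$. So it has at most $K^j$ exits during this time, unless $\sigma+v+Q_t$ is $j$-bad. For $t\le t^*$, Lemma~\ref{lem:survival}(b) gives
\[
\Pr[T_{h,z}>t]~\ge~e^{-tK^j}\Pr[\,\sigma+v+Q_t\text{ is not $j$-bad}\,]~\ge~e^{-tK^j}(1-1/m)-\pi_v(t).
\]
By Lemma~\ref{lem:survival}(a), $v$ is forced with probability at least $\E[T_{h,z}]$. We integrate over $t\in[0,t^*]$ and sum over $v$ to get
\[
\E[F(\sigma)]~\ge~(1-1/m)^2\,|\partial_g\sigma|/K^j-1.
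\]
The claim follows by averaging Lemma~\ref{lem:coding} (with $R=\{0,1\}^n$) over $P=\free(\rho)$ and the list, and then applying Jensen's inequality to the list.
\end{proof}

Suppose that $\rho$ is safe and $(j+1)$-bad. Since exits persist, there are a gate $g$ as in Claim~\ref{clm:safe} and a safe $\sigma\in\Max(g,\rho)$ with more than $K^{j+1}$ exits. Fix $g$, and apply Lemma~\ref{lem:counting} with $y=1$, using $1+4p\le2^{6p}$. The probability that such a $\sigma$ exists is at most
\[
\E\big[\one[\rho\subseteq g,\ \rho\text{ is safe},\ |\partial_g\rho|>K^{j+1}]\cdot2^{6p|\partial_g\rho|}\big].
\]
By~\eqref{eq:scales} we have $6p\le36\ln m/(mK^j)$. So Claim~\ref{clm:safe} bounds this expectation by $2^{1-\theta K}$, where $\theta\coloneqq1-(2+36\ln m)/m>0$. Moreover,
\[
\theta K~\ge~K-4-72\ln m~\ge~m+10\log n-4.
\]
Summing over at most $n2^m$ gates, we find that $\rho$ is $(j+1)$-bad with probability at most $m\delta_j+32n^{-9}\le\delta_{j+1}$.\qed

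\subsection{Proof of Lemma~\ref{lem:weights}}\label{sec:weights}

Let $w_1\equiv1$, so that (W2) is trivial for $j=1$. A nonempty gate of height~1 is a subcube, say of codimension~$a$. Its density is $2^{-a}$ and each of its subcubes has load $a$. This gives (W1).

\paragraph{Constructing $w_{j+1}$.}
Suppose that $w_j$ has been constructed, where $1\le j<D$. Define $q$ by $(1-p_{j+1})(1-q)=1-p_j$, so that $p_j/2\le q\le p_j$. The \emph{experiment} for a subcube $R$ is as follows.
\begin{enumerate}
\item[(i)] Include each coordinate in a set $B$ independently with probability $q$, and let $R'\coloneqq R+B$.
\item[(ii)] Give each $v\in B$ a clock of rate $1/q$. The other coordinates have rate $0$.
\item[(iii)] Accept each ring of $v$ with probability $w_j(R',v)$.
\end{enumerate}
A \emph{candidate} for $(R,u)$ is a pair $(h,z)$, where $h$ is a gate of height at most $j$, $z\in h\cap(R+u)$, and $u\in\partial_hz$. Candidates always exist, because half-cubes are gates. Define
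\[
w_{j+1}(R,u)~\coloneqq~\min\Big\{1,\ W_j\cdot\min_{(h,z)}\E\big[w_j(R',u)\,T_{h,z}\ \big|\ u\in B\big]\Big\},
\]
where the inner minimum is over all candidates. This number is positive and does not change when $R$ is replaced by $R+u$. Thus $w_{j+1}$ is a weight function.

\paragraph{Verifying (W1).}
Let $g$ have height $j+1$ and let $P\subseteq P'$. Sample a uniform $x$, run the experiment for $R\coloneqq x+P'$, and list the elements of $B$ in the order of their first accepted rings. Given $B$ and $R'$, the point $x$ is uniform in $R'$ and independent of the list. So Lemma~\ref{lem:coding}, applied inside $R'$, gives
\[
\E\big[\one[x+P\subseteq g]\cdot2^{F(x+P)}\big]~\le~1.
\]
Now fix $x$ with $x+P\subseteq g$. A witness $(h,z)$ for an exit $u$ of $x+P$ is a candidate for $(R,u)$. By Lemma~\ref{lem:survival}(a),
\[
\Pr[u\text{ is forced}]~\ge~q\cdot\E\big[q^{-1}w_j(R',u)\,T_{h,z}\ \big|\ u\in B\big]~\ge~w_{j+1}(R,u)/W_j.
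\]
Hence $\E[F(x+P)\mid x]\ge b_{j+1}(g,x+P,R)$, and (W1) follows by Jensen's inequality.

\paragraph{Verifying (W2).}
For the rest of this section we work in the following probability space. Sample $R\sim\Rs_{p_{j+1}}$ and a uniform $u\in[n]$. As a function of $(R,u)$, choose a minimising candidate $(h,z)$ and a subcube $\sigma_0\in\Max(h,R+u)$ containing $z$. Then run the experiment for $R$ conditioned on $u\in B$, and let $\sigma_r$ be the greedy subcube at time $r$. Writing $a_+\coloneqq\max\{a,0\}$, define
\[
H_r\coloneqq\frac1q\sum_{v\in B\cap\partial_h\sigma_r}w_j(R',v),\qquad
\Delta(r)\coloneqq\big(\E[H_r\mid R,u]-W_j\big)_+,\qquad
t^*\coloneqq\frac{\ln m}{W_j}.
\]

\begin{claim}\label{clm:hazard}
For $0\le r\le t^*$ we have $\E[\Delta(r)]\le O\big(W_{j-1}(1+rm^j)\big)$.
\end{claim}

We first deduce (W2) from the claim. Fix $(R,u)$ and let $\xi\coloneqq\E[\ln(1/w_j(R',u))\mid R,u]\ge0$. Apply Lemma~\ref{lem:survival}(b) for each value of $B$, and then Jensen's inequality. This gives
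\[
\E\big[w_j(R',u)\,\one[T_{h,z}>t]\ \big|\ R,u\big]~\ge~\exp\Big(-\xi-W_jt-\int_0^t\Delta(r)\,dr\Big).
\]
Integrating over $t\in[0,t^*]$, we obtain
\[
w_{j+1}(R,u)~\ge~e^{-\xi}\int_0^{t^*}W_je^{-W_jt}\exp\Big(-\int_0^t\Delta(r)\,dr\Big)\,dt.
\]
(The right side is at most $1$, so the cap in the definition of $w_{j+1}$ does no harm.) The measure $W_je^{-W_jt}\,dt$ on $[0,t^*]$ has mass $1-1/m$. Once normalised, it gives the event $t>r$ probability at most $e^{-W_jr}$. Another application of Jensen's inequality yields
\[
\ln\frac1{w_{j+1}(R,u)}~\le~\xi+\frac2m+\int_0^{t^*}e^{-W_jr}\Delta(r)\,dr.
\]
Now average over $(R,u)$. Given $u$, the subcube $R'$ is a sample from $\Rs_{p_j}$ with $u$ freed. So $\E[\xi]\le Cj/m$ by induction. By Claim~\ref{clm:hazard} and~\eqref{eq:scales}, the integral has expectation
\[
O\Big(\frac{W_{j-1}}{W_j}\Big(1+\frac{m^j}{W_j}\Big)\Big)~=~O(1/m).
\]
The implied constant does not depend on $C$. Hence (W2) holds for $j+1$ if $C$ is large enough.

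\begin{proof}[Proof of Claim~\ref{clm:hazard}]
Fix $r$, and write $b\coloneqq b_j(h,\sigma_r,R')$ and $N\coloneqq|B\cap\partial_h\sigma_r|$.

\medskip\noindent\emph{Reduction to the load.}
Let $f$ be a weight function and $v\ne u$. We claim that
\begin{equation}\label{eq:remove}
\E\big[\one[v\in B\cap\partial_h\sigma_r]\,f(R',v)\ \big|\ R,u\big]~\le~q\cdot\E\big[\one[v\in\partial_h\sigma_r]\,f(R',v)\ \big|\ R,u\big].
\end{equation}
Indeed, give every coordinate a clock of rate $1/q$ and ignore the clocks outside $B$. The greedy subcube does not depend on which rings are accepted. Fix all the clocks and the set $B\setminus\{v\}$, and compare the two runs with $v\in B$ and $v\notin B$. The value $f(R',v)$ is the same in both. If $v\in\partial_h\sigma_r$ in the first run, then $v$ was not freed by time $r$, so $\sigma_r$ is also the same in both. This proves~\eqref{eq:remove}.

Taking $f=w_j$ and treating $v=u$ separately, we get $\E[H_r\mid R,u]\le1/q+W_{j-1}\E[b\mid R,u]$. We have $1/q\le4W_{j-1}$ and $W_j=W_{j-1}\beta_j$. So it suffices to prove that
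\begin{equation}\label{eq:load}
\E\big[(b-\beta_j)_+\big]~\le~O(1+rm^j).
\end{equation}

\medskip\noindent\emph{The surrounding subcube.}
Let $\rho$ be obtained from $R+u$ by freeing all coordinates of $B$ that have rung by time $r$. Every coordinate that is free in $\rho$ and fixed in $\sigma_r$ is an exit of $\sigma_r$: either it was already an exit of $\sigma_0$, by maximality, or it was an exit when it rang. Thus $\sigma_r\in\Max(h,\rho)$. Also, $u$ is fixed in $\sigma_r$, because $u\in\partial_hz$.

The coordinates $v\ne u$ behave independently. Each is free in $R'$ with probability $p_j$, and free in $\rho$ with probability $p\coloneqq1-(1-p_{j+1})(1-q(1-e^{-r/q}))$. Let $\epsilon\coloneqq p/p_j$. Then
\[
m^{-j}~\le~p~\le~m^{-j}+r~\le~3\ln m/m^j\qquad\text{and}\qquad\epsilon~\le~(1+rm^j)/m~\le~1/24.
\]
Let $R^*\sim\Rs_{p_j}$, and let $\rho^*$ be an $\epsilon$-restriction of $R^*$. Given $u$, the pair $(\rho,R')$ is distributed as $(\rho^*,R^*)$ conditioned on $u\in\free(\rho^*)$. So for every nonnegative function $G$,
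\begin{equation}\label{eq:bias}
\E[G(u,\rho,R')]~=~\frac1{np}\,\E\sum_{v\in\free(\rho^*)}G(v,\rho^*,R^*).
\end{equation}

\medskip\noindent\emph{Error terms.}
By Lemma~\ref{lem:crude} and~\eqref{eq:bias}, the probability that $\rho$ is $j$-bad or $(j-1)$-bad is at most $2n^{-5}/p\le2n^{-4}$. This has two consequences. First, $\E|\partial_h\sigma_r|\le2m^j+1$, so~\eqref{eq:remove} with $f\equiv1$ gives
\[
\E[N]~\le~1+q(2m^j+1)~\le~3m.
\]
Second, if $h$ has height less than $j$ and $\rho$ is not $(j-1)$-bad, then $b\le K^{j-1}/W_{j-1}\le4\le\beta_j$. Since $b\le n$ always, the outcomes in which $h$ has height less than $j$ contribute at most $1$ to the left side of~\eqref{eq:load}.

\medskip\noindent\emph{The main term.}
For a gate $g$ of height $j$, a subcube $\sigma\subseteq g$, and a subcube $A$, let
\[
\Phi_{g,A}(\sigma)~\coloneqq~2^{\,b_j(g,\sigma,A)-24\epsilon|\partial_g\sigma\,\cap\,\free(A)|}.
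\]
Let $\ell\coloneqq\dim\rho-\dim\sigma_r$. Define $Y\coloneqq2^\ell\,\Phi_{h,R'}(\sigma_r)$ if $h$ has height $j$, and $Y\coloneqq0$ otherwise.

We bound $Y$ by the sum of the same expression over all gates $g$ of height $j$ and all $\sigma\in\Max(g,\rho)$ in which $u$ is fixed, and we apply~\eqref{eq:bias}. A subcube of codimension $k$ in $\rho^*$ is then counted for $k$ values of $v$, and $k2^k\le4^k$. Therefore
\begin{align*}
\E[Y]
&~\le~\frac1{np}\sum_g\E\sum_{\sigma\in\Max(g,\rho^*)}4^{\dim\rho^*-\dim\sigma}\,\Phi_{g,R^*}(\sigma)\\
&~\le~\frac1{np}\sum_g\E\big[\one[\rho^*\subseteq g]\cdot2^{b_j(g,\rho^*,R^*)}\big]
~\le~\frac{S_j}{np}~\le~2^{\beta_j}.
\end{align*}
The second inequality is Lemma~\ref{lem:counting} inside $R^*$ with $y=4$, together with $1+16\epsilon\le2^{24\epsilon}$. The third is (W1) for $w_j$, applied after conditioning on $\free(\rho^*)$ and $\free(R^*)$. The last uses $p\ge m^{-j}$.

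Every exit of $\sigma_r$ that lies in $\free(R')$ is either in $B$ or free in $\rho$. So there are at most $N+\ell$ such exits. Since $24\epsilon\le1$, we get $Y\ge2^{b-24\epsilon N}$ whenever $h$ has height $j$. In that case
\[
(b-\beta_j)_+~\le~\log\big(1+2^{-\beta_j}Y\big)+24\epsilon N.
\]
The first term on the right has expectation at most $1$, by Jensen's inequality. Adding up all contributions,
\[
\E\big[(b-\beta_j)_+\big]~\le~2+72\epsilon m~\le~2+72(1+rm^j).
\]
This proves~\eqref{eq:load}, and with it Claim~\ref{clm:hazard} and Lemma~\ref{lem:weights}.
\end{proof}

\section{Coding, survival, and counting}\label{sec:tools}

It remains to prove the three lemmas of Section~\ref{sec:overview}. They hold for circuits of any size.

\subsection{Proof of Lemma~\ref{lem:coding}}

We follow the argument of~\cite{PPZ99}. Let $I\coloneqq\free(R)\setminus P$, and let $\mathcal S$ be the family of subcubes of $g\cap R$ whose set of free coordinates is $P$. We view its members as strings in $\{0,1\}^I$, and we may assume that $\mathcal S\ne\emptyset$. Order $I$ so that the unlisted coordinates come first, followed by the listed ones in reverse order.

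Generate a random member of $\mathcal S$ one bit at a time in this order. If both values of the next bit can be extended to a member of $\mathcal S$, toss a fair coin. Otherwise take the only possible value.

Suppose that $v_i$ is forced for $\sigma\in\mathcal S$, with witness $(h,z)$. Let $\sigma'\in\{0,1\}^I$ agree with $\sigma$ on the bits generated before $v_i$ and differ from it at $v_i$. As a subcube of $R$, it agrees with $z$ outside $P\cup\{v_1,\dots,v_{i-1}\}$ and is free on $P$. It therefore meets $z+\{v_1,\dots,v_{i-1}\}\subseteq h$, and so $\sigma'\notin\mathcal S$. Thus no coin is tossed at $v_i$ on the way to $\sigma$.

It follows that $\sigma$ is generated with probability at least $2^{F(\sigma)-|I|}$. Hence $\sum_{\sigma\in\mathcal S}2^{F(\sigma)-|I|}\le1$, which is the required inequality.\qed

\subsection{Proof of Lemma~\ref{lem:survival}}

For (a), let $\tau$ be the time of the first accepted ring of $u$. It is exponential with rate $\mu\coloneqq\gamma_uw_u$. Let $T'\in(0,\infty]$ be the survival time when the clock of $u$ is ignored. Then $\tau$ and $T'$ are independent, and $T_{h,z}=\min\{\tau,T'\}$ because $u\in\partial_hz$. Hence
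\[
\Pr[\tau\le T']~=~\E[1-e^{-\mu T'}]~=~\mu\E[\min\{\tau,T'\}].
\]

For (b), give each coordinate $v$ two independent copies of its clock. Use the first copy until $v$ becomes an exit of the greedy subcube, and the second copy from then on. The switch happens at a stopping time, so the process has the same distribution as before.

Exits persist and their rings do not change the greedy subcube. So the path $(\sigma_r)_{r\ge0}$ is determined by the first copies. Given this path, the number of accepted rings that we use from the second copies up to time $t$ is Poisson with mean $\int_0^t\sum_{v\in\partial_h\sigma_r}\gamma_vw_v\,dr$. If this number is zero, then every coordinate of $Q_t$ is free in $\sigma_t$. In that case $z+Q_t\subseteq\sigma_t\subseteq h$, so $T_{h,z}>t$.\qed

\subsection{Proof of Lemma~\ref{lem:counting}}

If $\sigma\in\Max(h,\rho)$, then $\rho=\sigma+L$ for $L\coloneqq\free(\rho)\setminus\free(\sigma)$. By maximality, $L\subseteq\partial_h\sigma\cap\free(R)$. For any fixed subcube $\sigma\subseteq h\cap R$ and any such set $L$,
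\[
\Pr[\rho=\sigma+L]~=~\Big(\frac{2\epsilon}{1-\epsilon}\Big)^{|L|}\Pr[\rho=\sigma]~\le~(4\epsilon)^{|L|}\Pr[\rho=\sigma].
\]
So the left side of the inequality in the lemma is at most
\[
\sum_{\sigma\subseteq h\cap R}\Pr[\rho=\sigma]\,\Phi(\sigma)\sum_{L\subseteq\partial_h\sigma\cap\free(R)}(4\epsilon y)^{|L|},
\]
which equals the right side.\qed

\begin{thebibliography}{GRSS23}
\small

\bibitem[Ajt83]{Ajt83}
M.~Ajtai. $\Sigma^1_1$-formulae on finite structures. \emph{Annals of Pure and Applied Logic}, 24:1--48, 1983.

\bibitem[FSS84]{FSS84}
M.~Furst, J.~Saxe, and M.~Sipser. Parity, circuits, and the polynomial-time hierarchy. \emph{Mathematical Systems Theory}, 17:13--27, 1984.

\bibitem[GRSS23]{GRSS23}
M.~G\"o\"os, A.~Riazanov, A.~Sofronova, and D.~Sokolov. Top-down lower bounds for depth-four circuits. In \emph{FOCS}, 2023. ECCC TR23-049.

\bibitem[H\aa s86]{Has86}
J.~H{\aa}stad. Almost optimal lower bounds for small depth circuits. In \emph{STOC}, pages 6--20, 1986.

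\bibitem[Hir17]{Hir17}
S.~Hirahara. A duality between depth-three formulas and approximation by depth-two. arXiv:1705.03588, 2017.

\bibitem[HJP95]{HJP95}
J.~H{\aa}stad, S.~Jukna, and P.~Pudl\'ak. Top-down lower bounds for depth-three circuits. \emph{Computational Complexity}, 5(2):99--112, 1995.

\bibitem[Kor26]{Kor26}
O.~Korten. Top-down lower bounds for all depths. arXiv:2609.38677, 2026.

\bibitem[LZ26]{LZ26}
X.~Li and Y.~Zhong. Short point lists for CNFs and stronger constant-depth circuit hardness. arXiv:2610.27127, 2026.

\bibitem[Ope26]{Ope26}
OpenAI. Beyond the square-root exponent for depth-three Boolean circuits. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[PPZ99]{PPZ99}
R.~Paturi, P.~Pudl\'ak, and F.~Zane. Satisfiability coding lemma. \emph{Chicago Journal of Theoretical Computer Science}, 1999.

\bibitem[Raz95]{Raz95}
A.~Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}, pages 344--386, 1995.

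\bibitem[Ros17]{Ros17}
B.~Rossman. Subspace-invariant $\mathrm{AC}^0$ formulas. In \emph{ICALP}, 2017.

\bibitem[Sch21]{Sch21}
D.~Scheder. PPSZ is better than you think. In \emph{FOCS}, 2021.

\bibitem[Tal14]{Tal14}
N.~Talebanfard. On the structure and the number of prime implicants of 2-CNFs. arXiv:1408.2662, 2014.

\bibitem[Tha22]{Tha22}
N.~Thapen. Notes on switching lemmas. arXiv:2202.05651, 2022.

\bibitem[Yao85]{Yao85}
A.~Yao. Separating the polynomial-time hierarchy by oracles. In \emph{FOCS}, pages 1--10, 1985.

\end{thebibliography}

\end{document}
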